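# Diffeomorphism groups in dimension at least three are boundedly acyclic

Claude

*Autonomous unpublished manuscript*

## 1. Results

Manifolds are smooth, second countable and without boundary. Let $G^r(M)$ be the group of $C^r$ diffeomorphisms of $M$ (homeomorphisms if $r=0$) that are joined to the identity by a compactly supported isotopy. We regard it as a discrete group. A group $G$ is *boundedly acyclic* if $H^\ell_b(G;\mathbb R)=0$ for all $\ell>0$.

**Theorem A.** *Let $M$ be any manifold of dimension $n\ge3$. Then $G^r(M)$ is boundedly acyclic for $1\le r\le\infty$. If $n\ne4$, so is $G^0(M)$.*

Dividing by a boundedly acyclic normal subgroup does not change bounded cohomology [MR]. So for closed $M$ in this range,
$$H_b^*(\mathrm{Diff}^r(M);\mathbb R)\cong H_b^*(\pi_0\mathrm{Diff}^r(M);\mathbb R).$$

**Theorem B.** *Let $M$ be closed and connected, of dimension $n\ge3$. Every conjugation-invariant norm on $G^\infty(M)$ is bounded. Every element is a product of at most $C(n)$ commutators, where $C(n)$ depends only on $n$.*

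### Previous results

Bounded acyclicity was known for $G^0(\mathbb R^n)$ by Matsumoto–Morita [MM]. Monod–Nariman [MN] proved it for products of closed manifolds with Euclidean spaces, and Campagnolo–Fournier-Facio–Lodha–Moraschini [CFLM] for portable manifolds. All of these manifolds are open.

For closed manifolds, Monod–Nariman computed the bounded cohomology for the circle, and in low degrees for spheres and certain 3-manifolds. Fournier-Facio–Monod–Nariman [FMN] asked about spheres in all degrees. Zhou [Zh] answered this for $S^n$ with $n\ge4$ and $r\ge1$, leaving open $S^2$, $S^3$ and the homeomorphism groups.

To my knowledge, those spheres were the only closed manifolds of dimension at least three with a complete answer. Theorem A treats every manifold, and includes $\mathrm{Diff}^r(S^3)$ and $\mathrm{Homeo}(S^n)$ for $n=3$ and $n\geq5$. The bound $n\ge3$ is sharp, because of the Euler class for $S^1$ and the quasimorphisms of Bowden–Hensel–Webb [BHW] for surfaces. We do not treat $S^2$, or homeomorphisms in dimension four.

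Theorem B concerns the boundedness problem of Burago–Ivanov–Polterovich [BIP]. They settled spheres and 3-manifolds. Tsuboi [Ts1, Ts2] settled dimensions at least five, and 4-manifolds without 2-handles. For surfaces see [BHW, Bö]. Theorem B settles the remaining dimension, four.

### Method

Our method is loosely related to Basualdo Bonatto's decoupling scheme [BB]. She decorates a manifold by submanifolds and restricts diffeomorphisms to the decorations. The fibre of this restriction is the diffeomorphism group of the complement. If filling in the decorations is a homology isomorphism, a spectral sequence shows that the decorations decouple from the manifold.

We also pass to the complement, with cocores of handles as decorations. We prove directly that they decouple in a different sense: any family of diffeomorphisms can be deformed and cut into a *bounded* number of pieces, on each of which some cocore does not move (§6). A spectral sequence then shows that filling in the cocores preserves bounded acyclicity (§7).

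The geometric input is a pair of multiple disjunction theorems (§§3–5). The first is of Goodwillie–Klein type. It includes arcs in 3-manifolds, the case excluded from [GK, Theorem A]; Kosanović [Ko] treated that case for the cubes of embedding calculus. The second concerns the middle dimension and holds after finger moves.

## 2. Conventions and standard tools

Throughout, $n\ge3$ and $I=[0,1]$. Until §6 everything is smooth. Submanifolds are closed subsets but need not be compact.

A *family* is a continuous map from a compact polyhedron to the diffeomorphism group, with all supports in one compact set. An *isotopy* is a family on $I$ starting at the identity. An isotopy applied to a set means its time-one map. Isotopies are multiplied pointwise, which agrees with concatenation up to homotopy rel endpoints.

We use isotopy extension [Pa] in the following form, obtained by cutting off.

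**(IE)** Let $X\subset M$ be closed. Let $e_{t,s}$, for $(t,s)\in T\times I$, be a continuous family of embeddings of a neighbourhood of $X$, equal to the inclusion outside a compact set. Then there is a family $\omega_{t,s}$ with $\omega_{t,0}=\mathrm{id}$ and $\omega_{t,s}e_{t,0}=e_{t,s}$ near $X$. It can be taken trivial for those $t$ for which $e_{t,s}$ is independent of $s$. If $e_{t,s}(X)$ misses a closed set $Z$ for all $t$ in a subpolyhedron, then $\omega_{t,s}$ can be taken supported off $Z$ for those $t$. Finitely many such conditions can be imposed together.

### Constrained families

A *system* is a finite collection $(Z_v)$ of submanifolds of one dimension $q\le n/2$. Its members have trivial normal bundles, are pairwise transverse, and have no triple points. Fix also a submanifold $P$ of dimension $p\le n/2$ with trivial normal bundle. We say that $g_t$ *misses* $Z$ if $g_t(P)\cap Z=\emptyset$.

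Let $N$ be a simplicial complex on some of the indices $v$, containing the empty simplex. Put
$$C(N)=\{(t_v):0\le t_v\le1,\ \{v:t_v\ne0\}\in N\}.$$
This is a contractible cubical complex. An *$N$-family* is a family $g$ on $C(N)$ that misses $Z_v$ whenever $t_v=1$. Homotopies are through $N$-families.

For a set $S$ of indices, $S$ also denotes the full simplex and $\partial S$ its boundary. With $[m]=\{1,\dots,m\}$, we have $C([m])=I^m$. We write $\partial_0=C(\partial[m])$ for the union of the faces $t_i=0$.

**(F1)** A homotopy on a subcomplex extends, cube by cube, because $c\times I$ retracts onto $c\times0\cup\partial c\times I$. Hence a $\partial S$-family extends to $S$ exactly when it is homotopic to a constant family missing all $Z_v$, $v\in S$. We then call it *fillable*.

**(F2)** Two $N$-families that agree near $P$ and coincide at one parameter are homotopic. We may rename $(P,g_t)$ as $(fP,g_tf^{-1})$. If $g$ misses a closed set $X$ everywhere, then by (IE) it is homotopic to $h_tg_{t_0}$ with $h$ supported off $X$. So we may regard it as a family in $M-X$.

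**(F3)** An $[m]$-family factors as
$$g_t=\chi_t\,g_*\,u_t,\qquad g_*=g_{(1,\dots,1)}.$$
Here $u_t$ is supported off $P$, and $\chi_t$ is supported off $Z_i$ when $t_i=1$. Moreover $\chi$ is homotopic to the identity through families with this property. To see this, apply (IE) along the segments from $(1,\dots,1)$ to $t$.

### Finger moves

Let $A$ and $Q$ have dimensions summing to $n-1$ or $n$. Let $\gamma$ be an arc from $A$ to $Q$, otherwise disjoint from both. A *finger move* pushes a small disc of $A$ along $\gamma$ and through $Q$, inside a tube around $\gamma$. Perturbing $\gamma$ or thinning the tube conjugates the move by an isotopy preserving $A$ and $Q$.

If the dimensions sum to $n-1$, the move is a crossing change. If they sum to $n$, it creates two intersection points paired by a Whitney disc. The inverse move is then homotopic to a Whitney move supported in any prescribed neighbourhood of that disc, followed by an isotopy creating no intersections.

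**Lemma 1.** *Let $\alpha$ be an isotopy, and let all dimensions be at most $n/2$.*

1. *Suppose $\dim A+\dim Q<n$, and both $A$ and $\alpha A$ miss $Q$. Then $\alpha\simeq w\kappa$ rel endpoints. Here $\kappa$ preserves $A$, and $w$ is a concatenation of finger moves and isotopies preserving $Q$.*

2. *Suppose $n=2k$, and both $A$ and $\alpha A$ form a system of dimension $k$ with $Q_1,\dots,Q_l$. Then $\alpha\simeq f'^{-1}\psi f\kappa$ rel endpoints. Here $\kappa$ preserves $A$ and $\psi$ preserves each $Q_i$. The isotopies $f$ and $f'$ are finger moves of $A$ and $\alpha A$, respectively, into the $Q_i$ along disjoint arcs. In particular $\psi fA=f'\alpha A$.*

*In (2), the arcs of $f$ can be chosen to miss finitely many further $k$-manifolds transverse to $A$ and the $Q_i$. The same holds for $f'$ and $\alpha A$.*

This is standard general position; for dimension four see [Qu, §4] and [GGH]. A generic isotopy has finitely many crossings in case (1), and finitely many births and deaths of intersection pairs in case (2). Between these events one applies isotopy extension. Seen from an intermediate time, a death followed by a birth consists of two finger moves. Their arcs can be made disjoint, so the moves commute. Thus all births can be put first.

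## 3. Two disjunction theorems

**Theorem 2.** *Suppose $p+q<n$, $S\neq\emptyset$, and $P\cap Z_v$ is compact for $v\in S$. Then every $\partial S$-family is fillable.*

The compactness assumption is automatic if $|S|\ge2$.

Now suppose $p=q=n/2$. A *move* on an $N$-family is either a homotopy or an *admissible finger move* of a member $Z_v$. The arc $\gamma$ of such a finger move starts on $Z_v$, ends on another member or at a free point, and is otherwise disjoint from the system. Admissible means that $g$ misses $\gamma$ on $\{t_v=1\}$. We take the tube so thin that $g$ misses it there too, so $g$ remains an $N$-family. A thinner tube gives the same result up to homotopy and ambient isotopy.

**Theorem 3.** *Suppose $p=q=n/2$, $|S|\ge2$ and $\partial S\subset N$. Every $N$-family becomes fillable on $\partial S$ after finitely many moves that change only members $Z_v$ with $v\in S$.*

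Both proofs are inductions on $|S|$, over all $M$, $P$ and systems at once. They share the following reduction.

### Copies of one constraint

Let $S=\{0,\dots,m\}$ with $m\ge1$, and let $g$ be a $\partial S$-family. Identify $C(\partial S)$ with an $m$-simplex $T$, so that $\{t_i=1\}$ is the facet $T_i$. For $J\subsetneq S$ put $T_J=\bigcap_{i\in J}T_i$, with $T_\emptyset=T$.

Choose a tubular neighbourhood $Z_0\times\mathbb R^{n-q}$ with three properties:

- the subsets $Z_0\times(\text{compact})$ are closed in $M$;
- it meets $P$ in a relatively compact set;
- it meets every other member in a union of fibres.

A *copy* is the image of some $Z_0\times\{y\}$ under an isotopy. When $p+q<n$, we use only the submanifolds $Z_0\times\{y\}$ themselves.

Each $g_t$ misses some copy. If $p+q<n$, this is Sard's theorem. Otherwise, take $t'\in T_0$. Then $g_{t'}$ misses $Z_0\times\{y\}$ for small $y$, and we apply $g_tg_{t'}^{-1}$ to this submanifold.

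Take a sufficiently fine iterated barycentric subdivision $\Theta$ of $T$. Each vertex $a$ then has a copy $K_a$ that $g$ misses on a compact convex set $B_a$ containing the star of $a$. Put $K_0=Z_0$ and $y_0=0$. After perturbation, the $K_a$ and the $Z_v$ form a system. We also arrange that the points $y_0$ and $y_a$ are distinct, with no three collinear.

These copies have the following property.

**(★)** Let $b\ne a$. Let $X$ be the union of a compact set and an image of $P$ under a compactly supported diffeomorphism. If $X$ misses $K_a$, then an isotopy moves $K_b$ off $X$. When $p+q<n$, this isotopy can be chosen to preserve every other member.

To prove this, first suppose both copies are product slices. The set $X\cap(Z_0\times[y_b,y_a])$ is compact and misses $K_a$. Push $K_b$ along the segment towards $K_a$, past this set, by a compactly supported fibrewise isotopy. In general, first undo the isotopies defining $K_a$ and $K_b$. In particular, (★) survives finger moves.

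### Reduction to horns

A *horn step* extends an $(a*\partial R)$-family to $a*R$. Here $a$ is one of the new vertices, $2\le|R|\le m+1$, and $R$ contains the index $b$ of a copy, possibly $b=0$.

**Lemma 4.** *The family $g$ extends to a larger complex, from which finitely many horn steps and restrictions lead to the full simplex $S$. All the complexes involved contain $\partial S$.*

*Proof.* For a subdivision $\Theta$ of $T$, define
$$N(\Theta)=\{J\cup\tau: J\subsetneq S,\ \tau\in\Theta,\ \tau\subset T_J\},$$
allowing $\tau=\emptyset$. Its simplices have at most $m+1$ vertices.

For our fine subdivision, extend the identity of $C(\partial S)$ to a map $\pi:C(N(\Theta))\to T$. We require that a cell on which the coordinates in $J\cup\tau$ equal $1$ be mapped into $T_J\cap\bigcap_{a\in\tau}B_a$. These sets are nonempty and convex, so $\pi$ exists by induction over cells. Then $g\pi$ is an $N(\Theta)$-family extending $g$.

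We now eliminate the new vertices. Suppose we have complexes $N'$ and $N$, a vertex $a$ of $N'$ not in $N$, and a simplex $\sigma$ of $N$, such that:

- the simplices of $N$ not in $N'$ are exactly those containing $\sigma$;
- for every such simplex $R$ and every $x\in\sigma$, we have $(R-x)\cup a\in N'$.

Add the pairs $R,\ R\cup a$ to $N'$ in order of increasing $|R|$. At each stage all faces $(R-x)\cup a$ are present, so the addition fills a horn. Then restrict to $N$. We apply this in three situations.

First, let $\Theta'$ be obtained from $\Theta$ by starring a simplex $\sigma$ at a point $a$. The conditions hold for $N'=N(\Theta')$ and $N=N(\Theta)$. Barycentric subdivision is a sequence of starrings, so we reach $N(T)$.

Second, let $a_i$ be the vertex of $T$ opposite $T_i$. For $0\le i\le m$, let $N_i$ have vertex set $S\cup\{a_i,\dots,a_m\}$. Its simplices are the sets containing none of
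$$S,\qquad\{0,\dots,i,a_i\},\qquad\{l,a_l\}\ \ (l>i).$$
Then $N_0=N(T)$. The conditions hold for $N'=N_i$, $N=N_{i+1}$, $a=a_i$ and $\sigma=\{i+1,a_{i+1}\}$. Indeed, a simplex $R\supset\sigma$ of $N_{i+1}$ omits one of $0,\dots,i$. This also gives $|R|\le i+2+(m-i-1)=m+1$.

Finally, $N_m=a_m*\partial S$, and one more horn step gives $S$. ∎

For a horn step it suffices to fill the face $t_a=1$. This is because $I^R\times I$ retracts onto $I^R\times1\cup C(\partial R)\times I$, preserving the faces $t_v=1$. So we must fill a $\partial R$-family that misses $K_a$ everywhere, while continuing to miss $K_a$. If $|R|\le m$, the induction hypothesis in $M-K_a$ does this.

There remains the case $|R|=m+1$. Relabel so that $R=[m]\cup\{b\}$, and write $K=K_b$ and $s=t_b$. Then $C(\partial R)$ is the union of the *bottom* $I^m\times0$ and the *sides* $\partial_0\times I$.

## 4. Proof of Theorem 2

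In the situation just described, work in $M-K_a$. Call a $\partial R$-family *special* if it has the form
$$g_{t,0}=h_t,\qquad g_{t,s}=\alpha_s\ \ (t\in\partial_0).$$
Here $h$ is supported off $K$ and is the identity on $\partial_0$. The isotopy $\alpha$ misses $Z_1,\dots,Z_m$ throughout, and $\alpha_1$ misses $K$. A right factor of $\alpha$ that preserves $P$ can be dropped by a homotopy.

**Lemma 5.** *Assume Theorem 2 for $m$ constraints. The following hold up to homotopy and renaming of $P$.*

*(a) Suppose $g$ is the identity on the sides. Suppose an isotopy $\varphi$ of $M$ preserves $K_a,Z_1,\dots,Z_m$, and $\varphi_1g_{t,0}$ misses $K$ for all $t$. Then $g$ is special.*

*(b) In a special family, an initial segment of $\alpha$ can be deleted, at the cost of changing $h$, in two cases:*

- *(i) it preserves $K,Z_1,\dots,Z_m$;*
- *(ii) it is a finger move of $P$ into $K$, supported off $Z_1,\dots,Z_m$.*

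*Proof.* (a) The families $\varphi_{\lambda(1-s)}g_{t,s}$, for $\lambda\in I$, form a homotopy. At $\lambda=1$ the sides are independent of $t$ and the bottom misses $K$. Rename $\varphi_1P$ as $P$. By (IE), the bottom agrees near $P$ with a family supported off $K\cup K_a$ and trivial on $\partial_0$. Now use (F2).

(b)(i) Call the segment $\theta$. Replace $(P,h)$ by $(\theta_\lambda P,\theta_\lambda h\theta_\lambda^{-1})$, and shorten $\alpha$ accordingly.

(b)(ii) Let $Y$ be the interior of the finger arc. It is a submanifold of $M''=M-K_a-K-P$. Apply (F3) in $M-K_a-K$ to write $h_t=\chi_th_*u_t$.

On $\partial_0$ we have $h_*u_t=\chi_t^{-1}$. Hence $u|\partial_0$ is a $\partial[m]$-family for $Y$ in $M''$, with constraints $h_*^{-1}Z_i$. Since $1+q<n$, Theorem 2 fills it by some $u'$.

Put $h'_t=\chi_th_*u'_t$. This agrees with $h_t$ near $P$ and is the identity on $\partial_0$. Also $h'_t(\overline Y)$ misses $Z_i$ when $t_i=1$. By compactness the same holds for a neighbourhood of $\overline Y$.

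Thin the finger so that it lies in this neighbourhood. This only inserts a segment of type (i) after the move. We can now shorten $\alpha$ through the finger move, keeping $h'$ fixed. ∎

*Proof of Theorem 2.* For $|S|=1$ this is general position. For $|S|=m+1$, it suffices to fill the $\partial R$-family at the end of §3.

Its restriction to $s=1$ is a $\partial[m]$-family in $M-K_a-K$. By induction it is homotopic to a constant missing all $Z_i$, $i\in[m]$. Rename $P$ so that this constant is the identity. Sliding $s$ to $1$ on the sides and using (F1), we make $g$ the identity on the sides.

The union of the sets $g_{t,0}(P)$ misses $K_a$. So (★) and Lemma 5(a) make $g$ special. Apply Lemma 1(1) to $\alpha$ in the complement of $K_a\cup Z_1\cup\dots\cup Z_m$. Lemma 5(b) then deletes all of $\alpha$.

The family now misses $K$ everywhere. Compose it with a retraction $I^m\times I\to C(\partial R)$ preserving the faces $t_i=1$, $i\in[m]$. This is a filling. ∎

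## 5. Proof of Theorem 3

Here $p=q=k$ and $n=2k\ge4$. Theorem 2 is available for any number of constraints.

**Lemma 6.** *Let $g$ be an $N$-family and $L\subset N$ a subcomplex. Suppose a finger move of $Z_v$ along $\gamma$ is admissible for $g|L$. Then it becomes admissible for $g$ after a homotopy that is stationary near $P$ on $C(L)$.*

*Proof.* Suppose $\gamma$ ends on $Z_w$. We first make $g$ miss $\gamma$ on $\{t_v=t_w=1\}$, if this set is nonempty. Work in $M-Z_v-Z_w$, where the interior of $\gamma$ is a submanifold. Proceeding cube by cube, we are given an $[l]$-family $g$ that misses $\gamma$ on $\partial_0$.

Write $g_t=\chi_tg_*u_t$ as in (F3). The arc $\chi_t^{-1}\gamma$ misses $Z_i$ when $t_i=1$, and misses $g_*P$ when $t\in\partial_0$. So $\chi^{-1}$ defines a $\partial[l+1]$-family for $\gamma$, with constraints $Z_1,\dots,Z_l,g_*P$. As $1+k<n$, Theorem 2 fills it.

By (IE), the filling agrees near $\gamma$ with $\omega_{t,s}\chi_t^{-1}$. Here $\omega$ is trivial for $s=0$ and for $t\in\partial_0$, and is supported off $Z_i$ when $t_i=1$. Then
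$$\chi_t\,\omega_{t,s}^{-1}\,\chi_t^{-1}\,g_t$$
is a homotopy rel $\partial_0$ to a family missing $\gamma$. Extend these homotopies by (F1).

Now $g$ misses a neighbourhood $O$ of $\gamma$ at all parameters in $C(L)\cup\{t_w=1\}$ with $t_v$ near $1$. (If $\gamma$ has a free end, omit $w$ and start here.) Take $O$ disjoint from the other members.

On $\{t_v=1\}$, the family misses an initial segment of $\gamma$. Let $\theta$ be an isotopy supported in $O-Z_v$ that stretches this segment over $\gamma$. Replace $g_t$ by $\theta_{\lambda(t_v)}g_t$, where $\lambda(1)=1$ and $\lambda$ is supported near $1$. ∎

Consequently, any sequence of moves on a subcomplex can be carried out on the whole complex, thinning tubes as necessary. So we may take $N=\partial S$, and we may use moves in the horn steps of Lemma 4. When the copies are finally discarded, a finger move into a copy becomes one with a free end.

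### The case $|S|=2$

After renaming, $g$ is an isotopy such that $P$ misses $Z_1$ and $g_1P$ misses $Z_2$. Put $A=g_1^{-1}Z_2$, which misses $P$. Perturb $g$ so that $A$ and $g_1P$ are transverse to $Z_1$.

Lemma 1(2) gives $g\simeq f'^{-1}\psi f\kappa$, with $\psi$ preserving $Z_1$. Choose the arcs of $f$ to miss $P$. Choose those of $f'$ to miss $g_1P$ and the other members. Then $f'$ is admissible, and we replace $Z_2$ by $f'Z_2=\psi fA$.

The family $g$ is now homotopic to $f'gf^{-1}\simeq\psi\kappa'$, where $\kappa'$ preserves $fA$. Traverse this path as $\psi_s$ followed by $\psi_1\kappa'_s$. The first half misses $Z_1$, and the second half misses $\psi fA$. Contracting the path to its midpoint shows that it is fillable.

### The case $|S|=m+1\ge3$

We must fill the $\partial R$-family at the end of §3.

*Step 1.* Apply the induction hypothesis in $M-K_a-K$ to the restriction to $s=1$. Extend the moves by Lemma 6. As in §4, we may then assume that $g$ is the identity on the sides.

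*Step 2.* By (★), $K$ is isotopic to a submanifold $A$ that the whole bottom misses. Perturb $A$ so that it forms a system with $K_a,Z_1,\dots,Z_m$. Lemma 1(2) gives finger moves $f$ of $A$ and $f'$ of $K$, and an isotopy $\psi$ preserving $K_a,Z_1,\dots,Z_m$, with
$$\psi fA=f'K.$$
Choose all arcs to miss $P$, and those of $f'$ to miss the remaining members. Then $f'$ is admissible, since $g$ is the identity at $s=1$. Replace $K$ by $f'K$.

Regard the bottom as the face $t_A=t_a=1$ of a family with constraints $A,K_a,Z_1,\dots,Z_m$, independent of $t_A$ and $t_a$. Apply Lemma 6 to the arcs of $f$ in turn. This deforms the bottom rel $\partial_0$ until it misses $fA$. Lemma 5(a), with $\varphi=\psi$, now makes $g$ special.

*Step 3.* Apply Lemma 1(2) to $\alpha$, $P$ and $K$, in the complement of $K_a\cup Z_1\cup\dots\cup Z_m$. It expresses $\alpha$ as finger moves, then an isotopy preserving $K$, then inverse finger moves. Delete the first two parts by Lemma 5(b).

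Now $P\cap K$ is paired by disjoint Whitney discs that miss $K_a,Z_1,\dots,Z_m$. Let $Y$ be the union of their interiors. We may take $\alpha$ to be a Whitney move supported in any prescribed neighbourhood of $\overline Y$.

*Step 4.* Write $h_t=\chi_th_*u_t$ in $M-K_a-K$. By (F3), left multiplication by $\chi_t^{-1}$ is realised by a homotopy. So we may assume
$$g_{t,s}=h_*\,u_t\,\alpha_s.\tag{1}$$
As in Lemma 5, $u|\partial_0$ is a $\partial[m]$-family for $Y$ in $M-K_a-K-P$, with system $(h_*^{-1}Z_v)$. A finite sequence of moves makes it constant. This follows from Theorem 2 if $k\ge3$, and from the induction hypothesis if $k=2$.

All these moves are compactly supported in the complement of $P\cup K\cup K_a$. By compactness, every disjointness condition on $Y$ in the sequence holds for one neighbourhood $O$ of $\overline Y$. Take $\alpha$ supported in $O$. Then
$$g_{t,s}(P)\subset h_*P\cup h_*u_t(O).$$
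So the sequence, transported by $h_*$, is a sequence of moves for the family (1).

At its end, $u$ is constant on $\partial_0$, and $u_t$ is still supported off $P$. Thus, by (F2), we may take (1) independent of $t$. It then misses every $Z_i$, $i\in[m]$, and the same formula fills it. ∎

## 6. Decoupling the cocores

Let $r$ and $n$ be as in Theorem A, and write $G=G^r$. Families are now $C^r$ and take values in $G$. Isotopy extension remains available; for $r=0$ it is due to Edwards–Kirby [EK].

Let $V$ contain an open subset $D\times\mathbb R^j$, where $j\ge n/2$ and $D$ is a disjoint union of copies of $\mathbb R^{n-j}$. For a point or closed ball $\beta\subset\mathbb R^j$, put $D_\beta=D\times\beta$. Assume these sets are closed in $V$.

**Smoothing.** Let $g$ be a family on a contractible polyhedron. Suppose $g_t(D_y)$ satisfies finitely many avoidance conditions as in (IE). Then $g$ can be made smooth near $D_y$ by composing with isotopies supported off the forbidden sets.

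For $r\ge1$ this follows by convolution and (IE). For $r=0$ and $n\neq4$ we use smoothing theory ([La]; see also [KK, Theorem 5.22 and its proof]). It states that the following square is homotopy cartesian, rel boundary: smooth and topological codimension-zero embeddings $H\to O$, mapping to linear and topological bundle maps.

Hence the homotopy fibre of $\mathrm{Emb}^{\rm sm}(H,O)\to\mathrm{Emb}^{\rm top}(H,O)$ is a space of paths between two linear structures on the tangent microbundle of $H$. It does not change when $O$ is enlarged. Take $H$ to be a thin tube around $D_y$. The family $g|H$ lifts to smooth embeddings in $O=V$, because it is homotopic to the inclusion. Induction over simplices then lifts it within the prescribed open sets, and (IE) finishes the argument.

Call a family *$\beta$-small* on a simplex if there is $x\in\operatorname{int}\beta$ such that, near $D_x$, the family is independent of the parameter in that simplex.

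**Proposition 7.** *Let $T$ be a PL $\ell$-ball and $\Sigma$ a triangulation of $\partial T$. There is a triangulation $\Sigma^+$ of $T$, extending $\Sigma$ and depending only on $\Sigma$, with the following property.*

*Let $\beta$ be a closed ball, $U\subset V$ an open set, and $g$ a family on $T$ with $g_t(D_\beta)\subset U$. Suppose $g$ is $\beta$-small on each simplex of $\Sigma$. Then $g$ is homotopic rel $\partial T$, through families mapping $D_\beta$ into $U$, to one that is $\beta$-small on each simplex of $\Sigma^+$.*

*Proof.* We induct on $\ell$. The case $\ell=0$ is trivial.

On each top simplex $\tau$ of $\Sigma$, the family is constant near some thin tube $D_{\beta_\tau}$ with $\beta_\tau\subset\operatorname{int}\beta$. Let $O_\tau$ be the image of this tube. Choose $y\in\operatorname{int}\beta$ outside all the $\beta_\tau$.

Call a homotopy *allowed* if it keeps $g(D_\beta)\subset U$ and is stationary on $D_{\beta_\tau}$ over $\tau$. It suffices to find an allowed homotopy to a family that is small on a triangulation depending only on $\Sigma$. The track of the boundary can then be attached as a collar, since it is small on each $\tau\times I$.

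*Step 1: boundedly many pieces, each missing a fixed cocore.*

For each $\tau$ take two indices $v=(\tau,0)$ and $v=(\tau,1)$, and write $\tau(v)=\tau$. Choose distinct points $x_v\in\operatorname{int}\beta_{\tau(v)}$. Let $Z_v$ be the constant image of $D_{x_v}$ over $\tau(v)$. By isotopies inside $O_{\tau(v)}$, make the $Z_v$ a smooth system in $U$.

By an allowed homotopy, make $g$ smooth near $D_y$. By (IE), $g_t=h_tg_{t_0}$ near $D_y$, for a smooth family $h$ in $U$ with $h_{t_0}=\mathrm{id}$. Put $P=g_{t_0}(D_y)$.

Let $N$ consist of the sets of indices whose simplices $\tau(v)$ have a common point. Let $N^0$ and $N^1$ be the full subcomplexes on the indices $(\tau,0)$ and $(\tau,1)$. Let $N^+$ be the union of $N$ and the full simplex on the indices $(\tau,1)$. Since $N$ deformation retracts onto $N^1$, the complex $N^+$ is contractible.

Nonempty intersections of the $\tau$ are contractible, as is $T$. So there is a map $\pi:C(N)\to T$ sending $\{t_v=1\}$ into $\tau(v)$. Then $h\pi$ is an $N$-family.

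Apply Theorem 2 (if $j>n/2$) or Theorem 3 (if $j=n/2$) to the missing simplices of $N^+$, in order of increasing size. This gives an $N^+$-family $h^+$. Only members indexed by $N^1$ have changed. So by (F1) we may assume $h^+=h\pi$ on $C(N^0)$.

Extend $\pi|C(N^0)$ to $\pi^+:C(N^+)\to T$, and set
$$g^+_t=h^+_t\,h_{\pi^+t}^{-1}\,g_{\pi^+t}.$$
This family maps $D_\beta$ into $U$ and equals $g\pi$ on $C(N^0)$.

For $f\in G(V)$ with $f(D_\beta)\subset U$, call $Z_v$ a *companion* of $f$ if an isotopy supported in $U-f(D_y)$ carries $f(D_{x_v})$ to $Z_v$. By (IE), this property persists along paths of such $f$ for which $f(D_y)$ misses $Z_v$. It also persists under admissible finger moves of $Z_v$.

For $t\in\tau(v)$, the submanifold $Z_v$ is initially a companion of $g_t$. Letting $t'$ run from $t$ to $t_0$ in $h_th_{t'}^{-1}g_{t'}$ shows that it is a companion of $h_tg_{t_0}$. After the moves, it is therefore a companion of $h_t^+g_{t_0}$ whenever $t_v=1$. By the same kind of path, it is a companion of $g_t^+$.

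Choose a PL map $\iota:T\to C(N^0)$ whose $v$-th coordinate is $1$ on $\tau(v)$ and is supported near $\tau(v)$. The composite $\pi\iota$ preserves each $\tau$, and is homotopic to the identity through such maps.

The union of the faces $\{t_v=1\}$ in $C(N^+)$ is homeomorphic to $|N^+|$, so it is contractible. Hence $\iota$ is homotopic rel $\partial T$ to a PL map $\iota'$ into that union. Triangulate $T$, subdividing $\Sigma$, so that $\iota'$ sends each top simplex into one face. These choices depend only on $\Sigma$.

Replace $g$ by $g^+\iota'$, which is an allowed homotopy. Now each top simplex $\rho$ has a fixed companion $Z_\rho$ for all $g_t$, $t\in\rho$. Write $x_\rho$ for the corresponding point $x_v$.

*Step 2: the $(\ell-1)$-skeleton.*

Choose a small ball $\beta'\subset\operatorname{int}\beta$ around $y$, disjoint from the $\beta_\tau$. By compactness, we may assume the companion property holds with $D_{\beta'}$ in place of $D_y$. Over a simplex $\sigma$, the family maps $D_{\beta'}$ into
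$$U_\sigma=U-\bigcup_{\rho\supset\sigma}Z_\rho-\bigcup_{\tau\supset\sigma}O_\tau.$$

Apply the induction hypothesis, with $\beta'$ and $U_\sigma$, to the simplices of dimension less than $\ell$, in increasing order. Extend each homotopy over the higher simplices by the usual retractions, which preserve these inclusions. The result is $\beta'$-small on a subdivision of the skeleton that depends only on $\Sigma$.

By (IE), we can realise this homotopy near $D_{\beta'}$ by isotopies supported in $U$, and off $O_\tau$ over $\tau$. It is then allowed, and it preserves the companions.

*Step 3: the top simplices.*

Fix $\rho$ and a point $t_1\in\rho$. Let $\omega$ be an isotopy supported in $U-g_{t_1}(D_{\beta'})$ that carries $g_{t_1}(D_{x_\rho})$ to $Z_\rho$. By (IE), there is a family $\psi$ on $\rho$, supported in $U-Z_\rho$, with $\psi_{t_1}=\mathrm{id}$ and $\psi_tg_{t_1}=g_t$ near $D_{\beta'}$. Put
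$$\bar g_t=\psi_t\,\omega_1\,g_{t_1}.$$
This family is constant near $D_{x_\rho}$.

Deform $g_t$ to $\psi_tg_{t_1}$ through $\psi_t\psi_{t'}^{-1}g_{t'}$, with $t'$ on the segment from $t$ to $t_1$. Continue to $\bar g_t$ through $\psi_t\omega_sg_{t_1}$. This homotopy is stationary near $D_{\beta'}$ and maps $D_\beta$ into $U$.

Insert this homotopy in a collar of $\partial\rho$, and use $\bar g$ on the remaining inner simplex. The inner simplex is small because of $D_{x_\rho}$. The prisms of the collar are small by Step 2. ∎

## 7. Proofs of Theorems A and B

Let $B(V)$ be the simplicial set of families $\Delta^\ell\to G(V)$, modulo left multiplication by constants. This is the complex used in Mather–Thurston theory. It is a connected Kan complex. Its fundamental group is the group of homotopy classes of isotopies, an extension of $G(V)$ with abelian kernel.

The mapping theorem [Gr, Iv] says that a connected space has the bounded cohomology of its fundamental group, and that quotients by amenable normal subgroups preserve bounded cohomology. It applies to Kan complexes, since these are simplicially homotopy equivalent to singular complexes. Hence
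$$H_b^*(B(V))\cong H_b^*(G(V)).$$

Say that $V$ has *type $j$* if it is a countable disjoint union of interiors of compact manifolds built from handles of index at most $j$. We first prove Theorem A for such $V$, by induction on $j$.

**The case $j<n/2$.** We use [CFLM, Theorem 1.3]: a group is boundedly acyclic if, for every finitely generated subgroup $H$, there is an element $u$ with $[H,u^iHu^{-i}]=1$ for all $i\ge1$.

Only finitely many components of $V$ meet the support of $H$. They have a compact spine of dimension less than $n/2$, and their compact subsets can be isotoped into any neighbourhood of it. By general position, some relatively compact neighbourhood $O$ of the spine is displaced by some $\theta\in G(V)$. Conjugate $H$ to be supported in $\theta O$, and choose $u$ with $u(O\cup\theta O)\subset O$. Then the criterion holds.

**The case $j\ge n/2$.** Write the union of the open $j$-handles as $D\times\mathbb R^j$, where $D$ is the union of the open cocores. Deleting $s\ge1$ parallel cocores from a $j$-handle replaces it by $s-1$ handles of index $j-1$. So
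$$V-(D_{x_0}\cup\dots\cup D_{x_i})$$
has type $j-1$. Its diffeomorphism type depends only on the number of distinct points among $x_0,\dots,x_i$.

Put $B_x=B(V-D_x)\subset B(V)$ and $B'=\bigcup_xB_x$. We first show that $B'$ is boundedly acyclic.

Consider the double complex whose $(i,\ell)$ term consists of the bounded functions of $(x_0,\dots,x_i;\sigma)$, where $\sigma$ is an $\ell$-simplex of $B_{x_0}\cap\dots\cap B_{x_i}$. For fixed $\ell$, it resolves $C_b^\ell(B')$. A contraction inserts, for each $\sigma$, a chosen $x$ with $\sigma\in B_x$.

For fixed $i$, the intersections are boundedly acyclic by induction. They have finitely many isomorphism types, so the open mapping theorem gives primitives with a uniform norm bound. The cohomology in the $\ell$ direction is therefore $\ell^\infty((\mathbb R^j)^{i+1})$, concentrated in degree zero. The resulting complex in $i$ is acyclic in positive degrees. Thus $B'$ is boundedly acyclic.

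Next we show that $H_b^*(B(V))\to H_b^*(B')$ is injective. Apply Proposition 7 with $U=V$ and a fixed $\beta$, by induction on $\ell$. For every $\ell$-simplex $\sigma$ of $B(V)$ we obtain a homotopy $F_\sigma$ on $\Delta^\ell\times I$, starting at $\sigma$ and compatible with faces. We choose it for one representative of $\sigma$ and extend by left translation. Its final family is small on a triangulation of $\Delta^\ell$ that is *independent of $\sigma$*.

Choose fundamental chains for these triangulations and for the prisms, compatibly with faces. Their images under $F_\sigma$ define a chain map $C_*(B(V))\to C_*(B')$, and a chain homotopy in $C_*(B(V))$ from it to the identity. In each degree the number of simplices is independent of $\sigma$, so both maps are bounded. Dualising gives the injectivity. Hence $G(V)$ is boundedly acyclic.

**Arbitrary $M$.** Exhaust $M$ by interiors $V_i$ of compact codimension-zero submanifolds. Their disjoint union has type $n$, so $\bigoplus_iG(V_i)$ is boundedly acyclic. Each $G(V_i)$ is a retract of this group. By the open mapping theorem, in each degree bounded cocycles on $G(V_i)$ have primitives with a norm bound independent of $i$.

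Restrict a bounded cocycle on $G(M)=\bigcup_iG(V_i)$ to each $G(V_i)$, and choose such primitives. Their pointwise ultralimit is a bounded primitive on $G(M)$. This proves Theorem A. ∎

*Proof of Theorem B.* Take $r=\infty$, and let $V$ be connected of type $j\ge n/2$. Proposition 7 with $\ell=1$ gives a universal constant $c$ such that every element of $G(V)$ is a product of at most $c$ elements, each lying in some $G(V-D_x)$.

A compact subset of $V-D_x$ can be isotoped in $V$ into $V-D_0$. So each factor is conjugate in $G(V)$ to an element of $G(V-D_0)$. The manifold $V-D_0$ is connected and has type $j-1$.

Starting from $M$, after at most $n$ steps we reach a connected manifold of type less than $n/2$. Such a manifold is portable. For portable manifolds, Burago–Ivanov–Polterovich [BIP] proved that every conjugation-invariant norm on $G^\infty$ is bounded and that commutator length is at most two. Both conclusions pass back up the induction, with $C(n)=2c^n$. ∎
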